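\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bp}{\mathbf{p}}

\begin{document}

\title{On the convergence and the recurrence of\\ the Poincar\'e continued fraction algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Poincar\'e algorithm on $n$ coordinates converges almost everywhere for every even $n$, while for odd $n\ge3$ its cylinders shrink to a segment. This convergence does not come from recurrence: for every even $n\ge6$, almost every orbit eventually leaves each compact subset of the open simplex, and the explicit invariant measure is totally dissipative. The proofs use the natural extension of the algorithm and its self-duality.
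\end{abstract}

\section{Introduction}\label{sec:intro}

The first thing one asks of a continued fraction algorithm is that the digits of a point determine that point. The usual proof goes through recurrence. One finds an invariant measure equivalent to Lebesgue measure, for instance by the natural extension method of Arnoux and Nogueira \cite{AN}, and one shows that orbits keep returning to a region where the algorithm expands. This works for the algorithms of Brun, Selmer and Jacobi--Perron, and for many others \cite{Sch,CN,Fou}.

The algorithm of Poincar\'e \cite{Poi} has resisted this treatment. It sorts a vector $\bx\in\R_+^n$ and takes successive differences:
\[
F(\bx)=(x_{\sigma(1)}-x_{\sigma(2)},\dots,x_{\sigma(n-1)}-x_{\sigma(n)},\,x_{\sigma(n)}),
\qquad x_{\sigma(1)}>\dots>x_{\sigma(n)}.
\]
Its digits are the successive permutations $\sigma$; we ignore the null set where a tie occurs. Daniels \cite{Dan} found an invariant density, of infinite mass, for the projective map, and Parry \cite{Par} proved ergodicity for $n=2$. Nogueira \cite{Nog} showed that for $n=3$ the algorithm is neither convergent nor ergodic, and conjectured that ergodicity is decided by the parity of $n$. Arnoux and Labb\'e \cite{AL} record it among the algorithms for which the natural extension method gives no finite measure. In the framework of Fougeron \cite{Fou} it is the exception among the classical algorithms, and he leaves open, beyond $n=3$, whether an orbit can remain forever in a degenerate regime where one group of coordinates is negligible compared with the others.

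In this paper, we settle the question of convergence in all dimensions. Let $\Delta_t(\bx)$ be the closure of the set of points of the unit simplex which have the same first $t$ digits as $\bx$.

\begin{theorem}\label{thm:conv}
Let $n\ge2$. For almost every $\bx$, the set $\bigcap_t\Delta_t(\bx)$ is a single point if $n$ is even, and a nondegenerate segment with a rational endpoint if $n$ is odd.
\end{theorem}

One would expect the convergent cases to be the recurrent ones. They are not.

\begin{theorem}\label{thm:diss}
Let $n=3$ or $n\ge5$. For almost every $\bx$, the ratio between the largest and the smallest coordinate of $F^t(\bx)$ tends to infinity.
\end{theorem}

Thus, for even $n\ge6$, the algorithm converges although it has no conservative invariant measure in the Lebesgue class. We do not prove the ergodicity part of Nogueira's conjecture for even $n$, and our argument does not decide recurrence for $n=4$.

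The second coordinate of the natural extension is a vector of weights, which performs a Markov chain. Estimating such a chain at stopping times is an idea of Kerckhoff \cite{Ker}, developed in \cite{AGY,Fou}. We add two things. The first is a parity estimate: a large gap with an odd number of weights above it is unlikely to appear at a given place. The second is to apply this estimate backwards in time, which is possible because the algorithm is its own dual.

Section~\ref{sec:two} treats the case $n=2$ as an example. In Section~\ref{sec:chain} we construct the chain, and in Section~\ref{sec:holes} we prove the parity estimate. Theorem~\ref{thm:conv} is proved in Section~\ref{sec:conv} and Theorem~\ref{thm:diss} in Section~\ref{sec:diss}. Section~\ref{sec:remarks} contains some consequences and open questions.

\section{The case of two coordinates}\label{sec:two}

For $n=2$, the map $F$ is the subtractive Euclidean algorithm. Let $x_1,x_2$ be independent exponential variables with rates $q_1\le q_2$, and put $a=q_2/q_1$. With probability $a/(a+1)$ we have $x_1>x_2$, and the new coordinates are then independent exponential variables with rates $(q_1,q_1+q_2)$. Otherwise, the new rates are $(q_2,q_1+q_2)$. Hence the first $k$ digits are the identity with probability $a/(a+k)$. They are the identity and are followed by an exchange with probability
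\begin{equation}\label{eq:stall}
\frac{a}{(a+k)(a+k+1)},\qquad\text{and the rates become}\qquad\big((a+k)q_1,\,(a+k+1)q_1\big).
\end{equation}
We call such a run of identities a \emph{stall}. The length of a stall has infinite mean, so that the logarithms of the rates are only of order $t/\log t$ after $t$ steps.

\begin{remark}
The following picture guides the proofs, but is not used in them. For larger $n$, the coordinates form pairs of very different sizes, and each pair runs its own Euclidean algorithm. If $n$ is odd, one coordinate is left without a partner and stops decreasing. If $n$ is even, a pair which stalls for a very long time is overtaken by the other ones, and these encounters give convergence. An encounter of three pairs at once is too rare to happen infinitely often.
\end{remark}

\section{The natural extension as a Markov chain}\label{sec:chain}

Write $\bx=M_\sigma F(\bx)$; the $i$-th column of $M_\sigma$ is $e_{\sigma(1)}+\dots+e_{\sigma(i)}$. A \emph{weight vector} is a vector $\bq$ with $0<q_1\le\dots\le q_n$. The natural extension, in the sense of \cite{AN,AL}, is
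\[
\widetilde F(\bx,\bq)=(F(\bx),\bq'),\qquad \bq'=M_\sigma^\top\bq,\qquad q_i'=q_{\sigma(1)}+\dots+q_{\sigma(i)}.
\]
We write $(\bx(t),Q(t))=\widetilde F^t(\bx,\bq)$, and call \emph{step $t$} the passage from time $t$ to time $t+1$. The scalar product $\langle\bx(t),Q(t)\rangle$ is constant. The largest coordinate $\max\bx(t)$ decreases to a limit $\ell(\bx)$. We allow $n=1$, where $F$ is the identity.

Let $\PP_\bq$ be the law under which the $x_i$ are independent exponential variables with rates $q_i$. It is equivalent to Lebesgue measure. Since $M_\sigma$ is unimodular, a change of variables shows that the first digit is $\sigma$ with probability $\prod q_i/\prod q_i'$, and that $F(\bx)$ then has law $\PP_{\bq'}$. So $Q(t)$ is a Markov chain. At any stopping time $\tau$ of the sequence of digits, the conditional law of $\bx(\tau)$ is $\PP_{Q(\tau)}$. Looking at the first coordinate of $\bx(t)$ and letting $t\to\infty$, we get
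\begin{equation}\label{eq:ell}
\PP_\bq\big(\ell(\bx)\le\varepsilon,\ \sup\nolimits_tQ_1(t)\le M\big)\le\varepsilon M .
\end{equation}

We say that a step is \emph{split at $k$} if its digit preserves $\{1,\dots,k\}$. Below, $C$ and $c$ denote positive constants which do not depend on $\bq$.

\begin{lemma}\label{lem:basic}
Let $1\le k<n$.
\begin{enumerate}
\item[(a)] Each $Q_i(t)$ is nondecreasing, and $Q_{k+1}(t+1)\ge Q_{k+1}(t)+Q_k(t)$.
\item[(b)] The identity has probability at least $1/n!$, and any other digit at most $1/2$. The transposition $(k,k+1)$ has probability at least $c\,q_k/q_{k+1}$.
\item[(c)] A step fails to be split at $k$ with probability at most $n^2q_k/q_{k+1}$, and then $q'_k\ge q_{k+1}$.
\item[(d)] The probability of $t$ consecutive identities lies between $(1+t)^{-n^2}$ and $q_{k+1}/(tq_k)$. After any other digit, $q'_{l+1}\le2q'_l$ for some $l$.
\item[(e)] If $nq_k\le M$, then $\PP_\bq(q'_k>M)\le n^3q_k/\max(M,q_{k+1})$.
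\end{enumerate}
\end{lemma}

\begin{proof}
The identity minimizes every $q'_i$, which gives (a) and the first half of (b). The transposition changes only $q'_k$, by a factor at most $nq_{k+1}/q_k$. For (c) and (e), we must have $x_l>x_i$ for some $i\le k<l$, with $q_l>M/n$ in case (e), and $\PP_\bq(x_l>x_i)\le q_i/q_l$. The probability in (d) is $\prod q_i/\prod Q_i(t)$, and along identities we have $Q_i(t)\le(1+t)^{i-1}q_i$ and $Q_{k+1}(t)\ge tq_k$. Finally, if $\sigma(l)>\sigma(l+1)$, then $q'_{l+1}\le2q'_l$.
\end{proof}

By (a), the sum of $Q_k(t)$ over the times where $Q_{k+1}(t)\le M$ is at most $2M$. Together with (e), this gives:

\begin{corollary}\label{cor:jump}
Let $\tau$ be the first time with $Q_{k+1}\ge e^L$. If $e^s\ge n$ and $q_k\le e^{L+s}$, then $Q_k(\tau)>e^{L+s}$ with probability at most $2n^3e^{-s}$.
\end{corollary}

As long as the steps are split at $j$, the two groups of coordinates can be described exactly. Write $\bq=(\bq^A,\bq^B)$ and $\bx=(\bx^A,\bx^B)$, where $A$ refers to the first $j$ indices. Let $\bx^B(t)=F^t(\bx^B)$. Let $Q^A(t)$ be a copy of the $j$-dimensional chain, started at $\bq^A$ and independent of $\bx^B$, and let $|Q^A(t)|$ be the sum of its entries.

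\begin{lemma}\label{lem:split}
On the event that the first $t$ steps are split at $j$, the last $n-j$ coordinates of $\bx(t)$ are $\bx^B(t)$. On this event, the joint law of $\bx^B$ and of the restrictions of the $t$ digits to $\{1,\dots,j\}$ is the product law multiplied by
\[
\exp\Big(-\sum_{r<t}|Q^A(r)|\max\bx^B(r)\Big).
\]
Given these data, the first $j$ coordinates of $\bx(t)$ have law $\PP_{Q^A(t)}$.
\end{lemma}

\begin{proof}
Fix $\bx^B$ and put $m=\max\bx^B$. The first step is split when $\min\bx^A>m$, which has probability $e^{-m|\bq^A|}$. The vector $\by=\bx^A-(m,\dots,m)$ then has law $\PP_{\bq^A}$, and $F(\bx)=(F(\by),F(\bx^B))$. We conclude by induction.
\end{proof}

We now come to self-duality. For the rest of this section, we forget the order of the coordinates and record them as an increasing vector $\bz$. Let $\mu=\prod dz_i/z_i$, and let $\K$ be the transition operator of the chain $Q$. The preimages of $\bz$ are the vectors $\by$ of partial sums of its $n!$ orderings, and the Jacobian is $1$. So the image of a measure $f\mu$ has density $\sum_\by f(\by)\prod z_i/\prod y_i=\K f(\bz)$. In particular $\mu$ is invariant; this is the measure of Daniels. More generally, we have proved:

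\begin{lemma}\label{lem:dual}
If $\bx$ is distributed according to $f\mu$, the occupation measure of its orbit has density
\[
\sum_{t\ge0}\K^tf(\bz)=\E_\bz\sum_{t\ge0}f(Z(t)),
\]
where $Z(t)$ is the chain of weights started at $\bz$.
\end{lemma}

We will use this with two simple bounds. Put $\varphi(u)=ue^{-u}$. By the rearrangement inequality, the density $f_\bq$ of $\PP_\bq$ satisfies
\begin{equation}\label{eq:dens}
f_\bq(\bz)\le n!\prod_{i}\varphi(q_iz_{n+1-i}).
\end{equation}
Along every path of the chain, for all $b>0$ and $k<n$,
\begin{equation}\label{eq:clock}
\sum_{t\ge0}bZ_k(t)\,e^{-bZ_{k+1}(t)/3}\le6 .
\end{equation}
Indeed, each term is at most the integral of $e^{-u/6}$ from $bZ_{k+1}(t)$ to $b(Z_{k+1}(t)+Z_k(t))$, and these intervals do not overlap by Lemma~\ref{lem:basic}(a).

\section{Holes and parity}\label{sec:holes}

\begin{definition}
Let $j\le n$ be odd. An interval $I$ is a \emph{hole} of index $j$ for $\bq$ if the $j$ largest numbers $\log q_i$ are at least $\sup I$, and the other ones are at most $\inf I$. For $w\ge1$, we say that $\bq$ is \emph{$\beta$-tame at $(L,w)$} if none of the intervals $[L+u,\,L+u+(w+u)^\beta]$, $u\ge0$, is a hole.
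\end{definition}

Tameness is preserved when $\beta$ or $w$ increases. Every $\bq$ is tame at $(L,w)$ when $L\ge\log q_n$. In this section, ``large'' means larger than a constant which depends only on the dimension and on the exponents.

\begin{proposition}\label{prop:holes}
For each $n$ there is $0<\gamma<1/2$ such that the following holds in all dimensions up to $n$. If $w$ is large and $\bq$ is $\gamma$-tame at $(L,w)$, the probability that $[L,L+w]$ is a hole for some $Q(t)$ is at most $\exp(-w^\gamma)$.
\end{proposition}

The proof is by induction on the index. We first draw three consequences. If the proposition is known when only the holes of index at most $j$ are counted, in its hypothesis and in its conclusion, then so are these consequences, with the same proofs. We write $\beta^*=\beta\gamma/2$ and $\beta_1=(1/2)^*$.

\begin{lemma}\label{lem:persist}
Let $0<\beta\le1/2$. If $w$ is large and $\bq$ is $\beta^*$-tame at $(L,w)$, then, outside an event of probability $\exp(-w^{\beta^*})$, every $Q(t)$ is $\beta$-tame at $(L,w)$.
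\end{lemma}

\begin{proof}
A state which is not $\beta$-tame has a hole $[L+u,L+u+w_u]$, with $u\ge0$ an integer and $w_u=(w+u)^{2\beta/3}$. Since $(w+u+v)^{\beta/2}\le w_u+v$ for $v\ge0$, the vector $\bq$ is $\gamma$-tame at $(L+u,w_u)$. We sum the bounds $\exp(-w_u^\gamma)$.
\end{proof}

\begin{lemma}\label{lem:speed}
Let $n-k$ be odd and $u\ge0$. There are at most $C\exp((w+u)^\beta)$ times at which $Q(t)$ is $\beta$-tame at $(L,w)$ and $\log Q_k(t)\in[L+u,L+u+1]$.
\end{lemma}

\begin{proof}
If $t_1<t_2$ are two such times, then Lemma~\ref{lem:basic}(a) and tameness give
\[
(t_2-t_1)e^{L+u}\le Q_{k+1}(t_2)\le\exp\big(L+u+1+(w+u+1)^\beta\big).\qedhere
\]
\end{proof}

Define $S(\bx)=\sum_{t\ge0}(1+t)^2\max\bx(t)$.

\begin{lemma}\label{lem:decay}
Let $n$ be even and $w$ be large. If $q_1\ge e^L$ and $\bq$ is $\beta_1$-tame at $(L,w)$, then $S(\bx)\le e^{w-L}$ outside an event of probability $2\exp(-w^{\beta_1})$.
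\end{lemma}

\begin{proof}
By Lemma~\ref{lem:persist}, we may stop the chain when it ceases to be $\frac12$-tame. Until then, Lemma~\ref{lem:speed} gives
\[
\sum_t\frac{(1+t)^2}{Q_1(t)}\le Ce^{-L}\sum_{u\ge0}(1+u)^2e^{3\sqrt{w+u}-u}\le Ce^{3\sqrt w-L}.
\]
The conditional expectation of $\max\bx(t)$ is at most $n/Q_1(t)$, and Markov's inequality applies.
\end{proof}

The inductive step rests on the next lemma: in odd dimension, the smallest weight does not travel far.

\begin{lemma}\label{lem:freeze}
Let $j\ge3$ be odd, and assume Proposition~\ref{prop:holes} for the holes of index at most $j-2$, which are the only ones counted here. There is $\beta>0$ such that, in dimension $j$, if $w$ is large, $\bq$ is $\beta$-tame at $(L,w)$ and $q_1\le e^{L+w/4}$, then
\[
\PP_\bq\big(\sup\nolimits_tQ_1(t)>e^{L+w/2}\big)\le2\exp(-w^\beta).
\]
\end{lemma}

\begin{proof}
Put $\beta_2=\beta_1^*$, $\beta_3=\beta_2/4$ and $\beta=\beta_3^*$. Let $g=\sqrt w$, and $L_i=L+w/4+ig$ for $0\le i\le g/4$. Denote by $\tau(L')$ the first time with $Q_2\ge e^{L'}$. By Lemma~\ref{lem:persist} and Corollary~\ref{cor:jump}, outside an event of probability $\exp(-w^\beta)+Cge^{-g/4}$, all the states are $\beta_3$-tame at $(L,w)$, and $Q_1(\tau(L_i))\le e^{L_i+g/4}$ for all $i$.

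Suppose that these two properties hold at time $\tau(L_i)$. We claim that, with conditional probability at least $c$,
\begin{equation}\label{eq:win}
Q_1(\tau(L_{i+1}))\le e^{L_{i+1}-g/3}.
\end{equation}

Fix a large constant $s$. We first find $L'\in[L_i+g/4,L_i+g/2]$ such that the present state is $\beta_2$-tame at $(L',s)$. Consider a maximal hole, and let $[L+v,L+v+\lambda]$ be its part above $L$, so that $\lambda<(w+v)^{\beta_3}$. If it contains $[L'+u,L'+u+(s+u)^{\beta_2}]$, then $u\le\lambda^{1/\beta_2}\le(w+v)^{1/4}$. Hence $|L'-L-v|\le(w+v)^{1/4}$, and $v\le2w$. Each of the at most $j$ maximal holes therefore excludes an interval of length at most $2(3w)^{1/4}$, and some $L'$ remains.

By Lemma~\ref{lem:persist} and Corollary~\ref{cor:jump}, with conditional probability at least $1/2$, the state at time $\tau(L')$ is $\beta_1$-tame at $(L',s)$ and has $Q_1\le e^{L'+s}$. Lemma~\ref{lem:decay} then applies to its last $j-1$ weights. By Lemma~\ref{lem:split}, all the later steps are split at $1$ with probability at least $\frac12\exp(-e^{2s})$. In that case $Q_1$ never changes again, and \eqref{eq:win} holds. This proves the claim.

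So \eqref{eq:win} holds for some $i$, outside a further event of probability $(1-c)^{g/4-1}$. Take the first such $i$. By Lemma~\ref{lem:basic}(c) and Lemma~\ref{lem:speed}, the probability that $Q_1$ changes after $\tau(L_{i+1})$, while the states are tame, is at most
\[
C\sum_{u\ge0}\exp\big((2w+u)^{\beta_3}-g/3-u\big)\le e^{-g/4}.
\]
Since $L_{i+1}\le L+w/2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:holes}]
Assume the statement for the indices at most $j-2$; this is no assumption if $j=1$. We bound the probability that $[L,L+w]$ becomes a hole of index $j$, when $\bq$ is tame with a sufficiently small exponent. Put $k=n-j+1$. If $k\ge2$ and $q_{k-1}>e^L$, such a hole never appears. Otherwise, tameness gives $q_k\le e^{L+w/4}$. If $j\ge3$, Lemma~\ref{lem:persist} allows us to assume that all the states are $\beta$-tame at $(L,w)$ for the smaller indices, with $\beta$ as in Lemma~\ref{lem:freeze}.

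Let $\tau$ be the first time with $Q_k>e^L$. We show that $Q_k(\tau)\le e^{L+w/4}$ outside an event of probability $Ce^{-w/10}$. If $j=1$ this always holds, because a step multiplies $Q_n$ by at most $n$. If $j\ge3$, we sum the bound of Lemma~\ref{lem:basic}(e), with $M=e^{L+w/4}$, over $t<\tau$. The times with $Q_{k+1}\le e^{L+w/8}$ contribute at most $2n^3e^{-w/8}$. By Lemma~\ref{lem:speed}, the other times contribute at most $C\sum_{u\ge w/8-1}e^{\sqrt{w+u}-u}$.

Let $\by$ consist of the last $j$ coordinates of $\bx(\tau)$. By \eqref{eq:ell} and Lemma~\ref{lem:freeze}, or directly if $j=1$, we have $\ell(\by)>e^{-L-3w/4}$ outside an event of probability $C\exp(-w^c)$.

Suppose now that $[L,L+w]$ is a hole of index $j$ at time $t$. Then $t\ge\tau$. If $k\ge2$, the steps between $\tau$ and $t$ are split at $k-1$, for otherwise $Q_{k-1}$ would exceed $e^L$. So the last $j$ coordinates of $\bx(t)$ are $F^{t-\tau}(\by)$, and
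\[
e^{L+w}\ell(\by)\le\langle\bx(t),Q(t)\rangle=\langle\bx,\bq\rangle .
\]
The right side has mean $n$, so it exceeds $e^{w/4}$ with probability at most $ne^{-w/4}$. The total probability is at most $C\exp(-w^c)$, and we conclude by decreasing $\gamma$.
\end{proof}

Taking $L=\log q_n$ and the index $j=n$, and using \eqref{eq:ell}, we obtain:

\begin{corollary}\label{cor:odd}
If $n$ is odd, then almost surely $Q_1(t)$ is bounded and $\ell(\bx)>0$.
\end{corollary}

For $n$ even and $k<n$ odd, let $\tau_L$ be the first time with $Q_k\ge e^L$. We say that the level $L$ is \emph{$s$-good for $Q_k$} if $\tau_L$ is finite, $Q(\tau_L)$ is $\beta_1$-tame at $(L,s)$, and $Q_k(\tau_L)\le e^{L+s}$.

\begin{corollary}\label{cor:good}
Let $n$ be even and $s$ be large. Each level $L\ge\log q_n$ is $s$-good for $Q_k$ outside an event of probability $\delta(s)=2\exp(-s^{\beta_1^*})$. In particular, $Q_1(t)\to\infty$ and $\bx(t)\to0$ almost surely.
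\end{corollary}

\begin{proof}
Let $\tau'$ be the first time with $Q_{k+1}\ge e^{L+s/2}$. Outside such an event, all the states are $\beta_1$-tame at $(L,s)$, and $Q_k(\tau')\le e^{L+s}$ by Corollary~\ref{cor:jump}. Tameness gives $Q_k(\tau')>e^L$, so $\tau_L\le\tau'$. For the last assertion, let $s\to\infty$ and use $\max\bx(t)\le\langle\bx,\bq\rangle/Q_1(t)$.
\end{proof}

\section{Convergence}\label{sec:conv}

We show that a group of coordinates can almost never stay behind the others forever, except in the case given by Corollary~\ref{cor:odd}. For this, we compare the largest weight of one system with the smallest weight of another.

\begin{lemma}\label{lem:fast}
Let $n\ge2$ and $\varepsilon>0$. There is $\eta>0$ such that $\PP_\bq(\log Q_n(t)\ge\eta t/\log t)\ge1-\varepsilon$ for all large $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(b), each digit other than the identity at least doubles $\prod Q_i$. By (d), the run of identities which follows it has length at least $y$ with conditional probability at most $2/y$. So $r$ successive runs are all shorter than $r^2$ with probability at least $1-2/r$, and the sum of their lengths, truncated at $r^2$, has mean at most $Cr\log r$. We apply Markov's inequality.
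\end{proof}

\begin{lemma}\label{lem:slow}
If $n$ is even, then $\liminf_{t\to\infty}\frac{\log t}{t}\log Q_1(t)=0$ almost surely.
\end{lemma}

\begin{proof}
From any state, $Q_1$ stays constant during $y$ steps with probability at least $c/y$. Indeed, as long as it is constant, Lemma~\ref{lem:basic}(a) gives $Q_2(t)\ge(1+t)q_1$, and $Q_3(t)\ge(1+t)^2q_1/4$ if $n\ge4$. So the next digit fixes $1$ with probability at least
\[
\max\Big(\frac1{n!},\ 1-\frac1{t+2}-\frac{4n}{(t+1)^2}\Big).
\]

Fix $K$ and a large $s$, and consider the large levels $L\in2s\N$. Let $E_L$ be the event that $L$ is $s$-good for $Q_1$, and that $Q_1$ stays constant during the $y_L=\lceil KL\log L\rceil$ steps which follow $\tau_L$. This event is decided by time $\tau_{L+2s}$. By Corollary~\ref{cor:good} and Markov's inequality, the good levels carry at least half of any given partial sum of the divergent series $\sum1/y_L$, with probability at least $1-2\delta(s)$. Hence the sum of $1/y_L$ over the good levels diverges with at least this probability. By the conditional Borel--Cantelli lemma, infinitely many $E_L$ then occur.

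On $E_L$ we have $Q_1(y_L)\le e^{L+s}$, so the lower limit is at most $1/K$. It remains to let $s$ and $K$ tend to infinity.
\end{proof}

\begin{proposition}\label{prop:nosplit}
Let $1\le j<n$, and suppose that $j\ge2$ or that $n$ is even. Almost surely, infinitely many steps are not split at $j$.
\end{proposition}

\begin{proof}
By the Markov property and Lemma~\ref{lem:split}, it is enough to show that, for two independent systems of dimensions $j$ and $n-j$,
\[
\sum_t|Q^A(t)|\max\bx^B(t)=\infty\qquad\text{almost surely.}
\]
If $n-j$ is odd, this follows from Corollary~\ref{cor:odd}.

If $n-j$ is even, then $j\ge2$. Let $Q^B$ be the chain of the second system. Lemma~\ref{lem:slow} provides stopping times $t_i\to\infty$ of this chain with $\log Q^B_1(t_i)\le t_i/(i\log t_i)$. By independence and Lemma~\ref{lem:fast}, the probability that $|Q^A(t_i)|\ge Q_1^B(t_i)$ tends to $1$. Moreover, $Q_1^B(t_i)\max\bx^B(t_i)\ge\varepsilon$ with probability at least $1-\varepsilon$. By Fatou's lemma, the terms of the series tend to $0$ with probability at most $\varepsilon$, and $\varepsilon$ is arbitrary.
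\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Take $\bq=(1,\dots,1)$, and let $W_t$ be the product of the first $t$ matrices $M_\sigma$. The vertices of $\Delta_t(\bx)$ are $v_i(t)=W_te_i/Q_i(t)$. The new vertex $v_i(t+1)$ is the barycenter of $v_{\sigma(1)}(t),\dots,v_{\sigma(i)}(t)$, with their weights.

For a positive vector $\bp$, the quantity
\[
N_t(\bp)=\prod_i\langle\bp,v_i(t)\rangle^{-1}
\]
is, up to a constant factor, the likelihood ratio of the first $t$ digits under $\PP_\bp$ and $\PP_\bq$. It is a bounded martingale. So almost surely, for every rational $\bp$, it converges and the sum of its conditional variances is finite. By unique factorization of the limit of the polynomials $\prod_i\langle\cdot,v_i(t)\rangle$, the unordered family of the $v_i(t)$ converges. The set $\bigcap_t\Delta_t(\bx)$ is the convex hull of the limit points. For large $t$, we label each vertex by the limit point which is close to it.

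Let $n$ be even, and suppose that there are several labels. Choose a rational $\bp$ which separates them. Let $j=j(t)<n$ be such that $v_1(t),\dots,v_j(t)$ have the same label and $v_{j+1}(t)$ has another one. Compare the two digits given by the identity and by the transposition $(j,j+1)$. They produce the same new vertices, except for the $j$-th one. For the identity, this vertex is close to the first label. For the transposition, it gives a share at least $1/n$ to the other label. So the two values of $N_{t+1}(\bp)$ differ by an amount which is bounded below. By Lemma~\ref{lem:basic}(b), the finiteness of the sum of the variances implies
\[
\sum_tQ_{j(t)}(t)/Q_{j(t)+1}(t)<\infty .
\]
By Lemma~\ref{lem:basic}(c) and the conditional Borel--Cantelli lemma, every late step $t$ is split at $j(t)$. Such a step keeps the label of the first $j(t)$ vertices, so $j(t+1)\ge j(t)$. Hence $j(t)$ is eventually constant, and by Proposition~\ref{prop:nosplit} this has probability zero.

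Let $n$ be odd. By Corollary~\ref{cor:odd}, the integer $Q_1(t)$ is eventually constant. The weights are distinct for $t\ge1$, so the late digits fix $1$, and $v_1(t)$ is eventually a fixed rational point. Its share in the other barycenters tends to $0$, since $Q_2(t)\to\infty$. We apply the previous argument to $v_2(t),\dots,v_n(t)$. If they had several labels, all the late steps would be split at some $j\ge2$, which Proposition~\ref{prop:nosplit} excludes. So the limit set is a segment ending at a rational point. It is nondegenerate because it contains the direction of $\bx$, which is almost surely not rational.
\end{proof}

\section{Dissipativity}\label{sec:diss}

For odd $n\ge3$, Theorem~\ref{thm:diss} is already proved: the largest coordinate tends to $\ell(\bx)>0$, while $x_n(t)\le\langle\bx,\bq\rangle/Q_n(t)\to0$. {\em From now on, $n\ge6$ is even.} We fix $M>1$ and the initial weights. For large $T$, put
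\[
U_T=\{\bz\mid z_n\le Mz_1,\ e^{-2T}\le z_n\le e^{-T}\},\qquad\text{so that}\qquad\mu(U_T)\le CT ,
\]
where the coordinates are listed in increasing order and $C$ may depend on $M$.

We will wait for a stall of the first two coordinates of length almost $T$. This divides the occupation density by almost $T$, which is just short of what is needed. The missing factor will come from a small hole among the $n'=n-2\ge4$ other coordinates, through Lemma~\ref{lem:dual}. The parameters are
\[
h=\sqrt{\log T},\qquad s=h^{\gamma^*/3},\qquad y=\lceil Te^{-4ns}\rceil .
\]

\begin{definition}
A weight vector $\bp$ of dimension $n'$ is \emph{running} if $p_{l+1}\le e^sp_l$ for some $l$. It is \emph{marked} if this holds for some $l$ and, in addition, $p_{i+1}\ge e^hp_i$ for some odd $i\ne l+1$.
\end{definition}

\begin{lemma}\label{lem:reach}
The chain started at a running state reaches a marked state within $y$ steps, outside an event of probability $y^{-1/4}$.
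\end{lemma}

\begin{proof}
A running state which is not marked has $p_{l+1}\le e^hp_l$ for some $l\ge2$. Indeed, if it is running only through $l=1$, then $p_4<e^hp_3$. From this state, perform $\lceil e^h\rceil$ identities and then the transposition $(l,l+1)$. After the identities, we have $Q_2\ge e^hQ_1$ and $Q_{l+1}\le Ce^hQ_l$. So this sequence of digits has probability at least $e^{-Ch}$ by Lemma~\ref{lem:basic}(b) and (d). It leads to a marked state, with $i=1$.

Every digit other than the identity leads to a running state. Put $J=\lfloor y^{1/3}\rfloor$. Outside an event of probability $(1-e^{-Ch})^J$, a marked state is reached by the time $J$ such digits have occurred. By Lemma~\ref{lem:basic}(d), this takes at most $y$ steps, outside an event of probability $CJe^sy^{-2/3}$.
\end{proof}

Let $g_\bp=\sum_t\K^tf_\bp$ be the occupation density of the $n'$-dimensional algorithm with initial law $\PP_\bp$.

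\begin{lemma}\label{lem:gain}
If $\bp$ is marked, then $g_\bp\le Ce^s$. Moreover, there is a level $L_\bp$ such that $g_\bp(\bz)\le e^{-s^2}$ whenever $\bz$ is $\gamma$-tame at $(L_\bp,h/3)$.
\end{lemma}

\begin{proof}
Let $i$ and $l$ be as in the definition, and $k=n'-l$. Keeping the factors $l$ and $l+1$ in \eqref{eq:dens}, we get
\[
f_\bp(\bz)\le Ce^s\,p_lz_k\,e^{-p_lz_{k+1}/3}.
\]
By Lemma~\ref{lem:dual} and \eqref{eq:clock}, this gives $g_\bp\le Ce^s$.

Put $L_\bp=-\log p_i-2h/3$ and $I=[L_\bp,L_\bp+h/3]$. If $I$ is not a hole of index $i$ for $\bz$, then $p_iz_{n'+1-i}<e^{-h/3}$ or $p_{i+1}z_{n'-i}>e^{h/3}$. In both cases, the bound on $f_\bp(\bz)$ improves by a factor $Ce^{-h/3}$. In the first case, we use the factor $i$ of \eqref{eq:dens}, and $i\notin\{l,l+1\}$. In the second case, we use the factor $i+1$. It may be the factor $l$, but $\varphi(u)\le Ce^{-h/3}e^{-u/3}$ for $u\ge e^{h/3}$. Hence
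\[
g_\bp(\bz)\le Ce^s\big(e^{-h/3}+\PP_\bz(I\text{ is a hole for some }Z(t))\big),
\]
and Proposition~\ref{prop:holes} applies.
\end{proof}

We can now estimate the visits to $U_T$.

\begin{proposition}\label{prop:visit}
The probability that the orbit meets $U_T$ is at most $\exp(-(\log T)^c)$ for large $T$.
\end{proposition}

\begin{proof}
Consider the levels $L\in2s\N\cap[T/4,T/2]$ which are $s$-good for $Q_3$. Their arrival times $\tau_L$ are distinct. By Corollary~\ref{cor:good}, there are at least $T/(20s)$ of them, outside an event of probability $2\delta(s)$.

\emph{Attempts.} At such an arrival time we may start an attempt. To describe it, we reset the time to $0$ and call $\bq$ the present state. Put $a=q_2/q_1$, and use the notation of Lemma~\ref{lem:split} with $j=2$. The vector $\bq^B$ is $\beta_1$-tame at $(L,s)$, and $e^L\le q_3\le e^{L+s}$; in particular it is running. The attempt \emph{matures} if the next $y$ digits fix both $1$ and $2$. Otherwise it ends with the first digit which does not. We start the first attempt at the first arrival time, and each later one at the first arrival time which is not before the end of the previous attempt. We stop as soon as one of them matures.

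Let $k$ be the length of the first stall of $Q^A$. For $t\le k+1$, we have
\begin{equation}\label{eq:QA}
|Q^A(t)|\le4(1+t)e^{L+s}.
\end{equation}
The function $S$ is homogeneous of degree $1$, and the density of $\PP_{\bq^B}$ decreases along rays. So Lemma~\ref{lem:decay} gives
\[
\PP\big(S(\bx^B)\le e^{-L-s}\big)\ge e^{-2sn'}\,\PP\big(S(\bx^B)\le e^{s-L}\big)\ge\tfrac12e^{-2sn'}.
\]
By Lemma~\ref{lem:split} and \eqref{eq:QA}, the attempt matures with probability at least $e^{-3ns}a/(a+y)$. At most one attempt matures, hence
\begin{equation}\label{eq:budget}
\E\sum_{\text{attempts}}\frac a{a+y}\le e^{3ns}.
\end{equation}
The duration of an attempt, truncated at $y$, has mean at most
\[
\sum_{t<y}\frac a{a+t}\le C\,\frac a{a+y}\,y\log y .
\]
If no attempt matures, the attempts cover all the arrival times. By \eqref{eq:budget} and Markov's inequality, this happens with probability at most $2\delta(s)+Cse^{3ns}y\log y/T$, which is at most $2\delta(s)+e^{-s}$.

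\emph{Success.} Let $\rho$ be the first time at which the $n'$-dimensional chain, started at $\bq^B$ and driven by $\bx^B$, is marked. Call $\bp$ its state at that time. The attempt \emph{succeeds} if $k\ge y$, the steps $0,\dots,k+1$ are split at $2$, and $\rho\le y$. By Lemma~\ref{lem:split} and \eqref{eq:QA}, it matures without succeeding with probability at most
\[
\frac a{a+y}\Big(\PP(\rho>y)+\E\min\big(1,\,4e^{L+s}S(\bx^B)/y\big)\Big).
\]
By Lemma~\ref{lem:reach}, and by Lemma~\ref{lem:decay} with $w=h$, the last factor is at most $e^{-s^2}$. By \eqref{eq:budget}, the probability that some attempt matures without succeeding is at most $e^{3ns-s^2}$.

\emph{Visits before the end of the stall.} If the orbit meets $U_T$ before time $k+1$ of a successful attempt, then $\max\bx(k+1)\le e^{-T}$. But $Q_1(k)\le e^{T/2+s}$ and $Q_1(k+1)=Q_2(k)$. So $Q_1(k+1)\le e^{0.7T}$, unless $[0.6T,0.7T]$ is a hole at time $k$. The end of the stall is a stopping time. By Proposition~\ref{prop:holes}, these visits therefore have probability at most $e^{-0.3T}+\exp(-(T/10)^\gamma)$.

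\emph{Visits after the end of the stall.} Fix an attempt and a power of two $Y\ge(a+y)/2$, and put $b=Yq_1$. Sum the laws of $\bx(k+1)$, restricted to the event of success, over the values of $k$ with $Y\le a+k<2Y$. On this event, the first two coordinates of $\bx(k+1)$ are the largest ones. By \eqref{eq:stall} and Lemma~\ref{lem:split}, the resulting measure has density at most
\[
\frac{Ca}{Y^2}\,\varphi(bz_n)\,\varphi(bz_{n-1})\ \E\big[\mathbf 1_{\rho\le y}\,g_\bp(z_1,\dots,z_{n-2})\big].
\]
We apply Lemma~\ref{lem:dual} to this density, at a point $\bz\in U_T$. By \eqref{eq:clock}, along every path of the chain $Z$ started at $\bz$,
\[
\sum_t\varphi(bZ_n(t))\,\varphi(bZ_{n-1}(t))\le C .
\]

Fix $\bp$. Since $n$ is even, the holes of $\bz$ have length at most $\log M$, so $\bz$ is $\gamma^*$-tame at $(L_\bp,h/3)$. By Lemma~\ref{lem:persist}, all the $Z(t)$ are $\gamma$-tame at $(L_\bp,h/3)$, outside an event of probability $\exp(-(h/3)^{\gamma^*})$. A hole of $(Z_1,\dots,Z_{n-2})$ is a hole of $Z$, with index larger by $2$, so these shorter vectors are tame as well. Lemma~\ref{lem:gain} now bounds the occupation density at $\bz$ by
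\[
\frac{Ca}{Y^2}\Big(e^{-s^2}+e^s\exp\big(-(h/3)^{\gamma^*}\big)\Big)\le\frac{Ca}{Y^2}\,e^{-s^2}.
\]
We sum over $Y$ and over the attempts, and integrate over $U_T$. By \eqref{eq:budget}, the expected number of visits from the end of a successful stall onwards is at most
\[
CTe^{-s^2}\ \E\sum_{\text{attempts}}\frac a{(a+y)^2}\le\frac{CT}y\,e^{3ns-s^2}\le Ce^{7ns-s^2}.
\]
Since $s$ is a positive power of $\log T$, all the errors have the required size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diss}]
The bounds of Proposition~\ref{prop:visit} are summable over $T=2^m$. So almost every orbit meets only finitely many of the sets $U_{2^m}$. By Corollary~\ref{cor:good} it tends to $0$, hence $\max\bx(t)>M\min\bx(t)$ for all large $t$. This holds for every integer $M>1$.
\end{proof}

\section{Additional remarks}\label{sec:remarks}

\subsection{Invariant measures and inducing}

By Theorem~\ref{thm:diss}, for $n=3$ and for all $n\ge5$, the projective map is totally dissipative. The same is true of its natural extension, which is therefore not ergodic. No compact subset of the open simplex of positive measure carries a first return map defined almost everywhere. So the method of \cite{AN} gives here an explicit invariant measure which says nothing about visiting frequencies, even in the dimensions where the algorithm converges.

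\subsection{Degenerate regimes}

Corollary~\ref{cor:odd} and Proposition~\ref{prop:nosplit} tell which separations between large and small coordinates can last forever, a question raised in \cite{Fou}. There is none in even dimension. In odd dimension there is exactly one, which isolates a single coordinate, and it occurs almost surely. For even $n\ge6$, almost every orbit is asymptotically degenerate, but the place of the degeneracy never stops moving.

\subsection{Ergodicity}

A dissipative map which is not invertible can still be ergodic, as is the linear Euclidean algorithm (see \cite{Nog,MN}). So Theorem~\ref{thm:diss} does not contradict Nogueira's conjecture. It does show that, for even $n\ge6$, the conjecture cannot be proved by returning to a compact set, as is done for other algorithms in \cite{CN,Fou}. Ergodicity amounts to the constancy of $\bq\mapsto\PP_\bq(E)$ for every invariant set $E$, and these functions are harmonic for the chain $Q$. What remains to be proved is thus a Liouville property for a transient chain.

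\end{document}
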